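\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ds}{\frac{\mathrm d}{\mathrm ds}}

\title[Radial self-similar blow-up profiles]{Uniqueness and Morse index of radial self-similar blow-up profiles for the supercritical heat equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the bounded positive radial profiles of backward self-similar solutions of
\[
 u_t=\Delta u+u^p\quad\text{in }\R^3,\qquad p>5.
\]
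For each $k\ge2$, exactly one nonconstant profile meets the singular steady state $k$ times, and there are no other nonconstant profiles. This profile is radially nondegenerate and has radial Morse index $k$. The same holds for $u_t=\Delta u+e^u$ in $\R^3$. The method comes from the work of Tang and of Chen and Wang on nodal bound states: a bridge functional carries the sign of the shooting variation from one phase to the next, and a separation at a finite level gives uniqueness. Here the oscillation is not symmetric, the damping changes sign, and the constant profile is degenerate. We deal with all three obstacles by a bridge whose coefficient depends on the logarithmic slope of the solution.
\end{abstract}
\maketitle

\section{Introduction and main results}

The function $u=(T-t)^{-1/(p-1)}w(\abs{x}/\sqrt{T-t})$ solves $u_t=\Delta u+u^p$ in $\R^3$ if and only if
\begin{equation}\label{eq:power}
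 w''+\Bigl(\frac2r-\frac r2\Bigr)w'-\frac{w}{p-1}+w^p=0,\qquad w'(0)=0 .
\end{equation}
We assume that $p>5$, and call a bounded positive solution of \eqref{eq:power} on $[0,\infty)$ a \emph{profile}. The equation has the constant solution $\kappa=(p-1)^{-1/(p-1)}$ and the singular solution
\[
 w_*(r)=\Bigl(\frac{2(p-3)}{(p-1)^2r^2}\Bigr)^{1/(p-1)} .
\]
For $u_t=\Delta u+e^u$, the substitution $u=-\log(T-t)+w(\abs x/\sqrt{T-t})$ gives
\begin{equation}\label{eq:exp}
 w''+\Bigl(\frac2r-\frac r2\Bigr)w'-1+e^w=0,\qquad w'(0)=0 .
\end{equation}
In this case a \emph{profile} is a solution that is bounded above and for which $rw'$ is bounded, and we put $\kappa=0$ and $w_*=\log(2/r^2)$. In both cases the \emph{intersection number} of a profile is the number of zeros of $w-w_*$ in $(0,\infty)$.

Profiles describe type I singularities, and are therefore central to the theory of radial blow-up; see Matano and Merle \cite{MM04,MM09}. Their existence is well understood. Giga and Kohn \cite{GK} showed that every profile is constant when $p$ does not exceed the Sobolev exponent. Between the Sobolev and Joseph--Lundgren exponents, which in $\R^3$ means $p>5$, there are infinitely many profiles, by the work of Troy \cite{Troy}, Lepin \cite{Lepin} and Budd and Qi \cite{BQ}; see also \cite{FP,NS}. Eberly and Troy \cite{ET} treated the exponential nonlinearity. Bebernes and Eberly \cite{BE} proved that a nonconstant profile has intersection number at least two.

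Much less is known about the set of all profiles. Pol\'a\v cik and Quittner \cite{PQ} proved that it is countable in the above range. Collot, Rapha\"el and Szeftel \cite{CRS} constructed, for $p>5$ in $\R^3$, profiles with a large number of oscillations, determined their unstable spectrum, and proved their finite-codimensional stability. Their analysis perturbs from $w_*$, so it does not reach the first members of the family. These are the closest results known to us. They leave the following question open.

\medskip
\noindent\textbf{Problem.} Is a profile determined by its intersection number? Is every nonconstant profile radially nondegenerate, and what is its radial Morse index?
\medskip

The analogous question for sign-changing solutions of $\Delta u-u+\abs u^{p-1}u=0$ was answered by Tang \cite{Tang}. He extended the variational shooting method used for ground states by Kwong \cite{Kwong} to a phase-by-phase argument. Chen and Wang \cite{CW} treated a zero-mass double-power equation. They used bridge functionals to carry signs through regions where the natural comparison quantities change sign. They then concluded by a separation at a finite level, following Cort\'azar, Garc\'ia-Huidobro and Yarur \cite{CGY}. Other scalar-field equations are treated in \cite{ChW,LSZ,ZZ}. We adapt this scheme to \eqref{eq:power} and \eqref{eq:exp}, and solve the problem in three dimensions.

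\begin{theorem}\label{thm:main}
Consider \eqref{eq:power} with $p>5$, or \eqref{eq:exp}. For every integer $k\ge2$ there is exactly one profile $w_k$ with intersection number $k$. There are no other nonconstant profiles. Moreover,
\[
 \kappa<w_2(0)<w_3(0)<\cdots,\qquad w_k(0)\to\infty .
\]
\end{theorem}

The linearization at a profile is
\[
 L=\Delta-\tfrac12y\cdot\nabla-\tfrac1{p-1}+pw^{p-1},
 \qquad\text{respectively}\qquad
 L=\Delta-\tfrac12y\cdot\nabla+e^w .
\]
It is self-adjoint with compact resolvent in $L^2(\R^3,e^{-\abs y^2/4}\,\mathrm dy)$. Let $\Lambda_1>\Lambda_2>\cdots$ be its eigenvalues on radial functions.

\begin{theorem}\label{thm:index}
For the profile $w_k$,
\[
 \Lambda_1>\cdots>\Lambda_{k-1}>\Lambda_k=1,\qquad \Lambda_{k+1}<0 .
\]
On spherical harmonics of degree at least two, all eigenvalues of $L$ are negative.
\end{theorem}

The eigenvalue $1$ comes from changing the blow-up time. Thus $w_k$ has exactly $k-1$ other unstable radial modes and no neutral one.

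The proof has three ingredients. The first consists of two a priori constraints on a profile: a Pohozaev inequality, and the fact that all oscillation takes place in the region $w>\kappa$.

The second is the bridge. As in \cite{Tang,CW}, we combine two Wronskians of the shooting variation. In those papers the coefficient depends on the amplitude, and the oddness of the nonlinearity allows points of equal amplitude to be paired. The oscillation about $w_*$ has no such symmetry. Moreover, the constant profile has the neutral mode $1-r^2/6$, so an estimate near it has no room to spare. We use instead the coefficient \eqref{eq:g}, a piecewise linear function of the logarithmic slope that is exact at the constant profile. With this choice a single pointwise inequality carries the sign through every phase.

The third is a separation of neighboring shots at two finite levels of the slope. It shows that a zero count increases by exactly one at each profile.

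The bridge inequality uses the dimension in an essential way, and we make no claim in dimensions $n\ge4$. We also do not consider nonradial profiles or the harmonics of degree one.

Section~\ref{sec:prelim} sets up the shooting problem and the comparison identities. Section~\ref{sec:phase} proves the phase transition. Section~\ref{sec:tail} treats the variation on the tail and proves the spectral statement. Section~\ref{sec:global} contains the separation argument and the proof of Theorem~\ref{thm:main}.

\section{Shooting preliminaries and comparison identities}\label{sec:prelim}

Put $\mu=1/(p-1)$ for \eqref{eq:power} and $\mu=0$ for \eqref{eq:exp}, so that $0\le\mu<1/4$. Set
\[
 \lambda:=1-2\mu\in(\tfrac12,1],\qquad a:=1-4\mu=2\lambda-1\in(0,1].
\]
A dot denotes differentiation with respect to $s=\log r$. We use the Emden--Fowler variables
\[
 X:=(p-1)r^2w^{p-1}\quad\text{or}\quad X:=r^2e^w,
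 \qquad \sigma:=\dot X/X,\qquad \nu:=\dot\sigma,
\]
and the abbreviations
\[
 \eps:=\frac{r^2}2,\qquad q:=2-\sigma,\qquad
 \theta:=1-\mu q=\lambda+\mu\sigma,\qquad \xi:=X-2\lambda .
\]
Thus $q=-(p-1)rw'/w$ or $q=-rw'$. In the power case we follow a solution only while $w>0$. Both equations become
\begin{equation}\label{eq:system}
 \dot X=\sigma X,\qquad \dot\sigma=\nu=q\theta+\eps\sigma-X .
\end{equation}
The singular solution is $X\equiv2\lambda$, and the constant solution is $X=2\eps$. So the intersection number is the number of zeros of $\xi$, and $w>\kappa$ means $X>2\eps$. Note that $\ds\log(X/\eps)=-q$.

We shall use three other forms of the second equation:
\begin{align}
 \nu&=-\xi+\sigma(\eps-a-\mu\sigma)\label{eq:nu1}\\
 &=q(\theta-\eps)+2\eps-X\label{eq:nu2}\\
 &=q\Bigl(\mu\sigma-\frac\xi2\Bigr)-\frac\sigma2(X-2\eps).\label{eq:nu3}
\end{align}
Define
\[
 h:=a-\eps+2\mu\sigma,\qquad \varrho:=r^ae^{-r^2/4}X^{2\mu},
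 \qquad\text{so that}\qquad \dot\varrho=h\varrho .
\]
Differentiating \eqref{eq:nu1} and then using \eqref{eq:nu2}, we find
\begin{equation}\label{eq:nudot}
 \dot\nu+h\nu=\sigma(2\eps-X)=\sigma q(\eps-\theta)+\sigma\nu .
\end{equation}

The shooting parameter is $\alpha=(p-1)w(0)^{p-1}$ or $\alpha=e^{w(0)}$. The functions $X/r^2$ and $q/r^2$ depend smoothly on $(r,\alpha)$ up to $r=0$, and
\begin{equation}\label{eq:origin}
 X=\alpha r^2+O(r^4),\qquad q=\frac{\alpha-1}3r^2+O(r^4).
\end{equation}
The value $\alpha=1$ gives the constant solution. A double zero of $\sigma$ would force $X\equiv2\lambda$, and a double zero of $q$ would force $X\equiv2\eps$. Hence all zeros of $\sigma$ are simple, and so are those of $q$ when $\alpha\ne1$.

For $\alpha>1$ define
\[
 S(\alpha):=\sup\{s:\ \abs\sigma<2\text{ on }(-\infty,s)\}\in(-\infty,\infty],
\]
and let $\mathcal N(\alpha)$ be the number of zeros of $\sigma$ in $(-\infty,S(\alpha))$. On this interval $X/\eps$ decreases strictly, and
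\begin{equation}\label{eq:rough}
 \varrho\le\alpha^{2\mu}re^{-r^2/4},\qquad
 -h\ge\eps-1,\qquad \eps-a-\mu\sigma\ge\eps-1 .
\end{equation}
If $S(\alpha)$ is finite, the solution extends beyond it and $\sigma(S(\alpha))=\pm2$.

The monotonicity and asymptotics of profiles obtained in the next two subsections are known in substance; see \cite{BE,BQ,Lepin,PQ}. We prove them in the form that we need.

\subsection{The Pohozaev functional}

Let
\[
 J:=\nu+\tfrac12(4-\sigma^2)=\nu+\tfrac12q(2+\sigma).
\]
By \eqref{eq:nudot}, $\dot J+hJ=\sigma q(\eps-\theta)+\frac12hq(2+\sigma)$. Since $\theta=a+\mu(2+\sigma)$, this reduces to
\begin{equation}\label{eq:poh}
 \ds(\varrho J)=\tfrac12(a-\eps)q^2\varrho ,
\end{equation}
which is a local radial form of the identity of Giga and Kohn \cite{GK}.

\begin{lemma}\label{lem:J}
Let $\alpha\ne1$. If $J(s_0)\le0$, then $J<0$ to the right of $s_0$. If in addition $\sigma(s_0)\le2$, then $w$ is not a profile.
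\end{lemma}

\begin{proof}
The function $\varrho J$ tends to zero at $-\infty$. By \eqref{eq:poh} it increases strictly while $\eps<a$ and decreases strictly afterward. This proves the first assertion.

Suppose that $\sigma(s_0)\le2$ and that $w$ is a profile. For $s>s_0$ we have $\dot\sigma<-(4-\sigma^2)/2$, so $\sigma<2$ there and $\sigma\le-1$ for large $s$. When $\sigma\le-1$ and $\eps\ge6$, we have $q\le3\abs\sigma$, and \eqref{eq:system} gives
\[
 \dot\sigma\le\tfrac12\eps\sigma-\mu\sigma^2 .
\]
If $\mu>0$, then $\sigma$ blows up at a finite point, which is impossible for a positive solution. If $\mu=0$, then $rw'=\sigma-2$ is unbounded. Both are contradictions.
\end{proof}

\begin{lemma}\label{lem:profile}
Let $\alpha\ne1$. Then $w$ is a profile if and only if $\alpha>1$ and $S(\alpha)=\infty$. In that case $J>0$ on $\R$. If $\alpha>1$ and $S=S(\alpha)<\infty$, then $\nu(S)\ne0$.
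\end{lemma}

\begin{proof}
If $\abs\sigma<2$ on $\R$, then $w$ is a decreasing profile. Conversely, let $w$ be a profile, and suppose that $\sigma(s_0)\ge2$ for some $s_0$. If $\sigma$ later fell below $2$, there would be a point with $\sigma=2$ and $J=\nu\le0$, contrary to Lemma~\ref{lem:J}. So $\sigma\ge2$ on $[s_0,\infty)$. Since $w$ is bounded above, $X/(2\eps)$ increases to a finite limit $l$, and $\sigma-2$ is integrable at $+\infty$.

If $l\le1$, then \eqref{eq:nu2} gives $\nu>0$ whenever $\eps>2$ and $2<\sigma\le3$. As the zeros of $q$ are isolated, $\sigma-2$ is eventually bounded below by a positive constant, which contradicts integrability. If $l>1$, then $X\ge(2+2\delta)\eps$ for some $\delta>0$ and all large $s$, so $\nu\le\eps(\sigma-2-2\delta)$. There are arbitrarily late points with $\sigma<2+\delta$, and after such a point $\sigma$ falls below $2$. This is again a contradiction.

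Hence $\sigma<2$ on $\R$, so $\alpha>1$, and $J>0$ by Lemma~\ref{lem:J}. At a first point with $\sigma=-2$ we would have $J=\nu\le0$. Thus $S(\alpha)=\infty$.

Finally, let $S<\infty$. If $\sigma(S)=2$, then $\nu(S)\neq0$ because the zeros of $q$ are simple. If $\sigma(S)=-2$ and $\nu(S)=0$, then $J(S)=0$, so $J>0$ on $(-\infty,S)$ by Lemma~\ref{lem:J}. There $\ds(2+\sigma)>-2(2+\sigma)$, and $2+\sigma$ cannot vanish at $S$.
\end{proof}

\subsection{Phase geometry}

\begin{lemma}\label{lem:noreturn}
Let $\alpha>1$ and $s_0<S(\alpha)$. If $X\le2\eps$ and $\sigma\nu\ge0$ at $s_0$, then $\sigma\nu>0$ on $(s_0,S(\alpha))$, and $S(\alpha)<\infty$.
\end{lemma}

\begin{proof}
On $(s_0,S(\alpha))$ we have $X<2\eps$, and
\[
 \dot\sigma=\nu,\qquad \ds(\varrho\nu)=\varrho(2\eps-X)\sigma .
\]
Since $(\sigma,\nu)\ne(0,0)$ at $s_0$, the functions $\sigma$ and $\nu$ have a common strict sign on this interval, and $\varrho\abs\nu$ increases. If $S(\alpha)=\infty$, then \eqref{eq:rough} gives $\abs\nu\to\infty$, which contradicts $\abs\sigma<2$.
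\end{proof}

A \emph{phase} of a nonconstant profile is a maximal interval on which $\sigma\ne0$. It is \emph{ascending} if $\sigma>0$ and \emph{descending} if $\sigma<0$.

\begin{lemma}\label{lem:geometry}
Let $w$ be a nonconstant profile.
\begin{enumerate}[label=\textup{(\roman*)}]
\item At every point where $\sigma\nu>0$,
\begin{equation}\label{eq:constraint}
 X>2\eps\qquad\text{and}\qquad \sigma\nu<q\sigma\Bigl(\mu\sigma-\frac\xi2\Bigr).
\end{equation}
\item As $s\to\infty$, $\sigma\to0$, $\nu$ is bounded, and $X$ has a finite positive limit. Also $\sigma\xi>0$ for large $s$.
\item $\mathcal N(\alpha)$ is finite, and the intersection number of $w$ equals the number $\mathcal N(\alpha)+1$ of phases.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:noreturn} and \eqref{eq:nu3}.

If $X>2\eps$ on $\R$, then \eqref{eq:nu2} gives $\dot q>(\eps-1)q$, and $q$ would be unbounded. Hence $X<2\eps$ for large $s$, and then $\sigma\nu<0$ by Lemma~\ref{lem:noreturn}. So $\sigma$ has no late zeros and $\abs\sigma$ eventually decreases. In particular $q$ stays away from zero, and $X/\eps$ decays exponentially in $s$. By \eqref{eq:nu1}, \eqref{eq:rough} and $\sigma\nu<0$, for large $s$ we have
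\[
 \sigma\xi>0,\qquad (\eps-1)\abs\sigma\le\abs\xi,\qquad \abs\nu\le\abs\xi .
\]
Thus $\sigma$ decays exponentially in $s$, and (ii) follows.

Since $\sigma\to2$ at $-\infty$ and its zeros are simple, $\mathcal N(\alpha)$ is finite. At a zero of $\sigma$ we have $\nu=-\xi$. So $\sigma\xi<0$ near the left end of every phase, and $\sigma\xi>0$ near its right end. For the two infinite ends this follows from \eqref{eq:origin} and (ii). As $X$ is strictly monotone on a phase, $\xi$ vanishes there exactly once.
\end{proof}

The next lemma contains the theorem of Bebernes and Eberly \cite{BE} in our setting.

\begin{lemma}\label{lem:first}
For every $\alpha>1$ one has $\mathcal N(\alpha)\ge1$.
\end{lemma}

\begin{proof}
Let $I:=\nu+q\sigma$. From \eqref{eq:nudot} and $\eps-\theta+h=-\mu q$ we obtain
\[
 \ds\Bigl(\frac{\varrho XI}{\eps}\Bigr)=-(1+\mu)\sigma q^2\,\frac{\varrho X}{\eps}.
\]
Suppose that $\sigma>0$ on $(-\infty,S(\alpha))$. Then $\varrho XI/\eps$ decreases strictly from the limit zero at $-\infty$. Hence $\nu<0$, so $\sigma$ cannot return to $2$, and $S(\alpha)=\infty$. But then $\varrho XI/\eps\to0$ at $+\infty$ by Lemma~\ref{lem:geometry}(ii), a contradiction.
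\end{proof}

\subsection{Variation and connection identities}

Let $\phi:=\partial_\alpha\log X$, the derivative being taken at fixed $r$. Then $\dot\phi=\partial_\alpha\sigma$ and
\begin{equation}\label{eq:var}
 \ddot\phi+h\dot\phi+X\phi=0,\qquad
 \phi=\frac1\alpha+O(r^2),\qquad \dot\phi=-\frac{r^2}3+O(r^4).
\end{equation}
We compare $(\phi,\dot\phi)$ with the scaling direction $(\sigma,\nu)$ and with the direction $(\xi/X,\sigma)$, which dilates the $(X,\sigma)$-plane about the singular solution. Define
\[
 B:=\nu\phi-\sigma\dot\phi,\qquad
 M:=X\sigma\phi-\xi\dot\phi,\qquad
 D:=X\sigma^2-\xi\nu .
\]
By definition,
\begin{equation}\label{eq:connection}
 D\phi=\sigma M-\xi B,\qquad D\dot\phi=\nu M-X\sigma B .
\end{equation}
Equations \eqref{eq:nudot} and \eqref{eq:var}, together with $\nu+\xi+h\sigma=\mu\sigma^2$, give
\begin{equation}\label{eq:BM}
 \ds(\varrho B)=2\eps\sigma\phi\varrho,\qquad
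 \ds(\varrho M)=(1+\mu)X\sigma^2\phi\varrho .
\end{equation}
Put
\begin{equation}\label{eq:Pi}
 \Pi:=\xi^2+a\sigma\xi-2\lambda\mu\sigma^2=(X-\lambda q)(X-2\theta).
\end{equation}
Then \eqref{eq:nu1} yields
\begin{equation}\label{eq:D}
 D=\Pi+(1+\mu)X\sigma^2-\eps\sigma\xi .
\end{equation}

\begin{lemma}\label{lem:riccati}
Let $\beta:=2+2\mu$. Wherever $B\ne0$, the ratio $c:=2\eps M/(XB)$ satisfies
\begin{equation}\label{eq:riccati}
 D\dot c=\mathcal F(c):=(\beta-c)\sigma^2(cX-\eps\xi)+cq\Pi .
\end{equation}
Moreover, $B>0$ near $-\infty$, and $c\to\beta$ as $s\to-\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:BM},
\[
 \dot c=qc+\frac{2\eps\phi}{B}\,\sigma\bigl((1+\mu)\sigma-c\bigr),
\]
and $2\eps D\phi/B=cX\sigma-2\eps\xi$ by \eqref{eq:connection}. Multiply by $D$ and insert \eqref{eq:D} in the term $qcD$. The coefficient of $cX\sigma^2$ is then $(1+\mu)(q+\sigma)-c=\beta-c$. The coefficient of $\eps\sigma\xi$ is $-qc-\beta\sigma+2c=-\sigma(\beta-c)$. This proves \eqref{eq:riccati}. Finally, \eqref{eq:origin} and \eqref{eq:var} give $B=2r^2/(3\alpha)+O(r^4)$ and $M=2\beta r^2/3+O(r^4)$.
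\end{proof}

\section{Phase transition}\label{sec:phase}

In this section $w$ is a nonconstant profile. Thus $0<q<4$ and $0<\theta\le1$. Set
\begin{equation}\label{eq:g}
 \gamma:=\frac{\beta}{2+\lambda}=\frac{3-\lambda}{2+\lambda},\qquad
 g:=\gamma\bigl(\lambda+\max\{\sigma,0\}\bigr).
\end{equation}
The bridge functional is
\[
 \mathcal T:=\frac{2\eps}{X}M-gB=(c-g)B .
\]
We shall use
\begin{equation}\label{eq:constants}
 \gamma\lambda\ge\tfrac12,\qquad \gamma-\mu\ge\tfrac23 .
\end{equation}
These inequalities are equivalent to $(2\lambda-1)(2-\lambda)\ge0$ and $(1-\lambda)(4-3\lambda)\ge0$, respectively.

\begin{lemma}\label{lem:D}
One has
\begin{equation}\label{eq:Pibound}
 \Pi\ge-\tfrac12X\sigma^2\quad\text{if }\sigma\ge0,\qquad
 q\Pi\ge-\tfrac1\lambda X\sigma^2\quad\text{if }\sigma\le0 .
\end{equation}
Moreover, $D>0$ on $\R$.
\end{lemma}

\begin{proof}
Put $P=\lambda q$ and $Q=2\theta$. Both are positive, and $Q-P=\sigma$. By \eqref{eq:Pi},
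\[
 \Pi=\bigl(X-\sqrt{PQ}\bigr)^2-\frac{X\sigma^2}{(\sqrt P+\sqrt Q)^2}.
\]
The denominator is at least $P=\lambda q$. If $\sigma\ge0$, it is at least $Q+3P=\sigma+4\lambda q\ge2$. This proves \eqref{eq:Pibound}. Since $\lambda q>1$ when $\sigma<0$, it follows that $\Pi+X\sigma^2>0$ whenever $\sigma\ne0$.

If $\sigma=0$, then $D=\nu^2>0$. Let $\sigma\ne0$. By \eqref{eq:D}, $D>0$ provided that
\begin{equation}\label{eq:Dsuff}
 \eps\sigma\xi\le\mu X\sigma^2 .
\end{equation}
This covers the case $\sigma\xi\le0$. If $\sigma\xi>0$ and $\sigma\nu\le0$, then $\xi\nu\le0$ and $D\ge X\sigma^2>0$. If $\sigma\xi>0$ and $\sigma\nu>0$, then \eqref{eq:constraint} gives $\eps<X/2$ and $\sigma\xi<2\mu\sigma^2$, so \eqref{eq:Dsuff} holds.
\end{proof}

\subsection{Ascending phases}

\begin{lemma}\label{lem:up}
If $\sigma>0$, then $\mathcal F(g)\ge D\dot g$.
\end{lemma}

\begin{proof}
Here $\beta-g=\gamma q$ and $\dot g=\gamma\nu$. Hence $\mathcal F(g)-D\dot g=\gamma R$, where
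\begin{equation}\label{eq:R1}
 R=q\sigma^2(gX-\eps\xi)+(\lambda+\sigma)q\Pi-D\nu .
\end{equation}
Eliminate $\eps$ by \eqref{eq:D} and substitute $D=X\sigma^2-\xi\nu$. This gives
\begin{equation}\label{eq:R2}
 R=\xi\nu^2-2\sigma(\xi+\lambda\sigma)\nu+qH,\qquad
 H:=\lambda\Pi+X\sigma^2(g-\mu\sigma).
\end{equation}
By \eqref{eq:constants} and \eqref{eq:Pibound},
\begin{equation}\label{eq:H}
 g-\mu\sigma\ge\tfrac12+\tfrac23\sigma,\qquad H\ge\tfrac23X\sigma^3 .
\end{equation}

\medskip\noindent
\textbf{Case 1: $\xi\ge0$.}
If $\nu\le0$, every term in \eqref{eq:R2} is nonnegative. If $\nu>0$, then \eqref{eq:constraint} gives $\nu\le\mu q\sigma$ and $\xi\le2\mu\sigma$. Hence $\xi+\lambda\sigma\le\sigma$, and since $X>1$,
\[
 2\sigma(\xi+\lambda\sigma)\nu\le2\mu q\sigma^3\le\tfrac12q\sigma^3\le qH .
\]

\medskip\noindent
\textbf{Case 2: $\xi<0$ and $\nu\le0$.}
By \eqref{eq:R1} and Lemma~\ref{lem:D},
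\[
 R\ge q(\lambda+\sigma)(\gamma X\sigma^2+\Pi)\ge0 .
\]

\medskip\noindent
\textbf{Case 3: $\xi<0$ and $\nu>0$.}
Put $\tau:=\mu\sigma-\xi/2=\theta-X/2\in(0,1)$. By \eqref{eq:constraint}, $0<\nu<q\tau$. For fixed $X$ and $\sigma$, the right side of \eqref{eq:R2} is a concave polynomial in $\nu$, and it is nonnegative at $\nu=0$. So it suffices to consider $\nu=q\tau$. Since $\Pi=2\tau(\lambda q-X)$, its value there is $q\Psi$, where
\[
 \Psi=X\sigma^2(g-\mu\sigma)+Xq\tau^2+2\lambda(1-\mu)q\sigma\tau-(2+\lambda)X\sigma\tau .
\]
Now $2\lambda>X$ and $2+\lambda-(1-\mu)q=1+(1-\mu)\sigma\le1+\sigma$. With \eqref{eq:H}, we obtain
\[
 \frac\Psi X\ge q\tau^2-\sigma(1+\sigma)\tau+\sigma^2\Bigl(\frac12+\frac23\sigma\Bigr).
\]
If $\sigma\le1$, this quadratic in $\tau$ is nonnegative, because
\[
 (1+\sigma)^2\le4\le4(2-\sigma)\Bigl(\frac12+\frac23\sigma\Bigr).
\]
If $\sigma=1+x$ with $0\le x<1$, the quadratic decreases on $0\le\tau\le1$. Its value at $\tau=1$ is $\frac16\bigl(4x^3+(3x-1)^2\bigr)>0$.
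\end{proof}

\subsection{Descending phases}

\begin{lemma}\label{lem:down}
If $\sigma<0$, then $\mathcal F(g)\ge0=D\dot g$.
\end{lemma}

\begin{proof}
Put $z=-\sigma\in(0,2)$, so that $q=2+z$. Here $g=\gamma\lambda$ and $\beta-g=2\gamma$. Hence $\mathcal F(g)=\gamma\lambda R$, where
\[
 R=2\gamma Xz^2-\frac2\lambda\eps\xi z^2+q\Pi .
\]
If $\xi\le0$, then $R\ge(2\gamma-1/\lambda)Xz^2\ge0$ by \eqref{eq:Pibound} and \eqref{eq:constants}.

Let $\xi>0$. We first bound $\eps$. If $X\le2\eps$, then $\eps>\lambda\ge a$, so $\nu<0$ by \eqref{eq:nu1}. This contradicts \eqref{eq:constraint}. Thus $2\eps<X$. By \eqref{eq:system} and $J>0$,
\[
 q\eps<X+\eps z=q\theta-\nu<q\Bigl(\theta+1-\frac z2\Bigr).
\]
Since $\theta=\lambda-\mu z$, we conclude that
\begin{equation}\label{eq:epsbound}
 \eps<1+\lambda-\Bigl(1-\frac\lambda2\Bigr)z .
\end{equation}

Expanding $R$ in powers of $\xi$ gives
\[
 R=q\xi^2-\Bigl(aq+\frac2\lambda\eps z-2\gamma z\Bigr)\xi z+2\lambda(2\gamma-\mu q)z^2 .
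\]
Put $x=1/\lambda\in[1,2)$. By \eqref{eq:epsbound} and $\gamma\ge2/3$,
\[
 \frac2\lambda\eps z-2\gamma z
 \le2\Bigl(x+\frac13\Bigr)z-(2x-1)z^2
 \le\frac{(x+1/3)^2}{2x-1}\le2 .
\]
The last inequality holds at $x=1$ and $x=2$, and hence between them by convexity. Furthermore,
\[
 aq+2=\lambda(q+2)-(1-\lambda)z\le\lambda(q+2),\qquad
 2\gamma-\mu q\ge\tfrac43-2\mu=\tfrac13+\lambda\ge\tfrac43\lambda .
\]
Therefore
\[
 R\ge q\xi^2-(q+2)\xi(\lambda z)+\tfrac83(\lambda z)^2 .
\]
This quadratic form is nonnegative, since $(q+2)^2\le\frac{32}3q$ for $2\le q\le4$.
\end{proof}

\subsection{Propagation through all phases}

\begin{proposition}\label{prop:phase}
Along a nonconstant profile, $B>0$ and $\mathcal T\ge0$ on $\R$. In particular, $c\ge1/2$.
\end{proposition}

\begin{proof}
Let $(-\infty,s_*)$ be the maximal initial interval on which $B>0$. On it, except at the finitely many zeros of $\sigma$, Lemmas~\ref{lem:riccati}, \ref{lem:up} and \ref{lem:down} give
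\begin{equation}\label{eq:linear}
 D\,\ds(c-g)\ge\mathcal F(c)-\mathcal F(g)=K(c-g),\qquad
 K:=\sigma^2\bigl[(\beta-c-g)X+\eps\xi\bigr]+q\Pi .
\end{equation}
As $s\to-\infty$, both $c$ and $g$ tend to $\beta$, and $K=-4(\beta\alpha+\lambda)r^2+o(r^2)$. Choose $s_0<s_*$ such that $\sigma>0$ and $K<0$ on $(-\infty,s_0]$. On this interval $c-g$ increases wherever it is negative. A negative value would therefore contradict the limit $c-g\to0$ at $-\infty$. So $c\ge g$ on $(-\infty,s_0]$. Since $D>0$ and $g$ is locally Lipschitz, \eqref{eq:linear} extends this inequality to $(-\infty,s_*)$.

Suppose that $s_*<\infty$. Then $B(s_*)=0$, and $M(s_*)\ne0$ by \eqref{eq:connection}, because $\phi$ and $\dot\phi$ do not vanish together. Since $c\ge g>0$, it follows that $c\to+\infty$ as $s\uparrow s_*$. But the coefficient of $c^2$ in $\mathcal F(c)$ is $-X\sigma^2\le0$. So $\dot c\le C(1+c)$ near $s_*$ for some constant $C$, a contradiction. The last assertion follows from \eqref{eq:constants}.
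\end{proof}

\section{Terminal tail and variation}\label{sec:tail}

The next lemma will be applied both to the variation and to the difference of two shots.

\begin{lemma}\label{lem:cone}
Let $\ddot y=E\dot y-Vy$ on an interval $[s_1,s_2)$ where
\[
 \eps\ge4,\qquad E\ge\eps-1,\qquad 0\le V\le\eps/4 .
\]
If $\abs{\dot y}>\abs y$ at $s_1$, then on the whole interval $\abs{\dot y}>\abs y$ and $\ds\log\abs{\dot y}\ge E-V\ge2$.
\end{lemma}

\begin{proof}
While $\abs{\dot y}>\abs y$, the function $\abs{\dot y}$ grows at a rate of at least $(E-V)\abs{\dot y}\ge2\abs{\dot y}$. The function $\abs y$ grows at a rate of at most $\abs{\dot y}$. So their difference increases.
\end{proof}

\begin{proposition}\label{prop:tail}
Let $w$ be a nonconstant profile with intersection number $k$. Then $\phi$ has exactly $k$ zeros, all simple. For all large $s$,
\begin{equation}\label{eq:transversal}
 \abs{\dot\phi}>\abs\phi\ge e^{r^2/5},\qquad \sigma\dot\phi<0 .
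\end{equation}
\end{proposition}

\begin{proof}
Choose $s_1$ in the last phase such that $\eps\ge4$ and $X\le\eps/4$ for $s\ge s_1$. Suppose that $\abs{\dot\phi}\le\abs\phi$ on $[s_1,\infty)$. Then $\sigma\phi$ has a fixed sign there, and $\phi,\dot\phi=O(r)$. By Lemma~\ref{lem:geometry}(ii), $\varrho B$ and $\varrho M$ tend to zero. Integrating \eqref{eq:BM} over $(s,\infty)$, we find
\[
 \abs{c(s)}=\frac{2\eps}{X}\,\frac{\abs M}{\abs B}
 \le\frac{1+\mu}{X(s)}\,\sup_{[s,\infty)}X\abs\sigma\longrightarrow0 .
\]
This contradicts Proposition~\ref{prop:phase}.

Hence $\abs{\dot\phi}>\abs\phi$ at some point of $[s_1,\infty)$. Apply Lemma~\ref{lem:cone} with $E=-h$ and $V=X$. The inequality persists, and $\ds\log\abs{\dot\phi}\ge\eps-C$ for some constant $C$. So, for large $s$, $\phi$ has the sign of $\dot\phi$ and $\abs\phi\ge e^{r^2/5}$.

On each of the $k$ phases,
\[
 \ds\Bigl(\frac\phi\sigma\Bigr)=-\frac B{\sigma^2}<0 .
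\]
At a zero of $\sigma$ we have $\nu\phi=B>0$. So $\phi\neq0$ there, and $\phi/\sigma$ tends to $-\infty$ from the left and to $+\infty$ from the right. At $s=-\infty$ the quotient has the limit $1/(2\alpha)>0$. At $s=+\infty$ it is unbounded and decreasing, so it tends to $-\infty$. Hence $\phi$ has exactly one zero in each phase, and $\sigma\phi<0$ for large $s$. This also completes the proof of \eqref{eq:transversal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $w$ be any nonconstant profile with intersection number $k$. Put $\omega=w$ in the power case and $\omega=1$ in the exponential case. For radial $y$,
\[
 L(\omega y)=\frac{\omega}{r^2}\bigl(\ddot y+h\dot y+Xy\bigr).
\]
So $\omega\phi$ spans the radial solutions of $Lv=0$ that are regular at the origin. By \eqref{eq:transversal} and Lemma~\ref{lem:geometry}(ii), it is not square integrable with the Gaussian weight. Hence $0$ is not a radial eigenvalue. By Sturm's oscillation theorem \cite[Chapter~14]{Weidmann}, the number of positive radial eigenvalues equals the number of zeros of $\omega\phi$, which is $k$. By \eqref{eq:nudot}, $L(\omega\sigma)=\omega\sigma$. This eigenfunction is bounded and has $k-1$ zeros, so $\Lambda_k=1$.

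For the harmonics of degree $\ell\ge2$, consider $\psi=-rw'>0$. The equation gives $L(rw')=2\Delta w$, and therefore
\[
 \Bigl(L-\frac{\ell(\ell+1)}{r^2}\Bigr)\psi\le\Bigl(L-\frac6{r^2}\Bigr)\psi=2r\Bigl(-\frac{w'}r\Bigr)' .
\]
The right side is negative. Indeed, $J>0$ means $\dot q/q<2-q/2$, so
\[
 \ds\log\Bigl(-\frac{w'}r\Bigr)=-\mu q+\frac{\dot q}q-2<0 .
\]
The function $\psi$ is $O(r^2)$ at the origin, and $\psi,\psi'$ are bounded. Pairing the inequality with the positive principal eigenfunction of the sector shows that its largest eigenvalue is negative.
\end{proof}

\section{Finite-level separation and global uniqueness}\label{sec:global}

For $j\ge1$ define
\[
 \mathcal E_j:=\{\alpha>1:\ S(\alpha)<\infty,\ \mathcal N(\alpha)=j\},\qquad
 \mathcal G_j:=\{\alpha>1:\ S(\alpha)=\infty,\ \mathcal N(\alpha)=j\}.
\]
By Lemmas~\ref{lem:profile}, \ref{lem:geometry} and \ref{lem:first}, these sets partition $(1,\infty)$, and $\mathcal G_{k-1}$ parametrizes the nonconstant profiles with intersection number $k$. Each $\mathcal E_j$ is open. This follows from \eqref{eq:origin}, the simplicity of the zeros of $\sigma$, and the transversal exit in Lemma~\ref{lem:profile}.

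\subsection{Local separation}

\begin{proposition}\label{prop:local}
If $\alpha_*\in\mathcal G_j$, then for some $\delta>0$,
\[
 (\alpha_*-\delta,\alpha_*)\subset\mathcal E_j,\qquad
 (\alpha_*,\alpha_*+\delta)\subset\mathcal E_{j+1}.
\]
\end{proposition}

\begin{proof}
Let $X_*$, $\sigma_*$ and $\phi$ refer to $\alpha_*$. Fix $s_1$ in the last phase at which $\eps\ge4$, $X_*<\eps/4$, and \eqref{eq:transversal} holds. For $\alpha\ne\alpha_*$ put $y=\log(X/X_*)$, so that $\dot y=\sigma-\sigma_*$.

If $\alpha$ is close enough to $\alpha_*$, then $S(\alpha)>s_1$ and $\sigma$ has exactly $j$ zeros in $(-\infty,s_1]$. Moreover, at $s_1$,
\begin{equation}\label{eq:start}
 \sigma\sigma_*>0,\qquad X<\eps/4,\qquad \abs{\dot y}>\abs y,\qquad
 (\alpha-\alpha_*)\sigma_*\dot y<0 .
\end{equation}
On $[s_1,S(\alpha))$, equation \eqref{eq:nu1} gives
\[
 \ddot y=\bigl(\eps-a-\mu(\sigma+\sigma_*)\bigr)\dot y-Vy,
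\]
where $V$ lies between $X$ and $X_*$. Since $X/\eps$ and $X_*/\eps$ decrease, Lemma~\ref{lem:cone} applies. So $\dot y$ keeps its sign and grows exponentially. Hence $S(\alpha)<\infty$, and $\sigma$ exits through the level $2\operatorname{sgn}\dot y$.

By Lemma~\ref{lem:noreturn}, $\sigma$ has at most one zero in $(s_1,S(\alpha))$. By \eqref{eq:start}, the exit level has the sign of $\sigma(s_1)$ if $\alpha<\alpha_*$, and the opposite sign if $\alpha>\alpha_*$. So there is no such zero in the first case and exactly one in the second.
\end{proof}

\subsection{Global shooting topology}

\begin{lemma}\label{lem:ends}
The set $\mathcal E_1$ contains an interval $(1,1+\delta)$, and $\mathcal N(\alpha)\to\infty$ as $\alpha\to\infty$.
\end{lemma}

\begin{proof}
For $\alpha=1$, the solution of \eqref{eq:var} is $\phi=1-r^2/6$. So, for $\alpha>1$ close to $1$, we have $X<2\eps$ at $r=3$ and $\sigma>0$ for $r\le3$. By Lemma~\ref{lem:first}, $\sigma$ has a first zero before $S(\alpha)$. It lies in $r>3$, and hence $X<2\eps$ there. Lemma~\ref{lem:noreturn} now gives $\alpha\in\mathcal E_1$.

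As $\alpha\to\infty$, the functions $X$ and $\sigma$, regarded as functions of $\sqrt\alpha\,r$, converge smoothly on compact sets to the regular solution of \eqref{eq:system} with $\eps=0$. This limit is the regular radial solution of $\Delta U+U^p=0$, respectively $\Delta U+e^U=0$, in $\R^3$. Along it $q>0$, because $\dot q=X>0$ at any zero of $q$. Also $J>0$ by \eqref{eq:poh} with $\eps=0$ and $\varrho=r^aX^{2\mu}$. So $\abs\sigma<2$. By Joseph and Lundgren \cite{JL}, for $p>5$ and for the exponential, this solution meets the singular solution infinitely often. Thus its $\sigma$ has infinitely many simple zeros, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\mathcal G=\bigcup_j\mathcal G_j$ is closed in $(1,\infty)$, since every $\mathcal E_j$ is open. Its points are isolated by Proposition~\ref{prop:local}, and it does not accumulate at $1$ by Lemma~\ref{lem:ends}. So every bounded interval contains only finitely many of its points.

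The function $\mathcal N$ is constant on each component of $(1,\infty)\setminus\mathcal G$, and equals $1$ on the first component. By Proposition~\ref{prop:local}, at each point of $\mathcal G$ it is continuous from the left and jumps up by exactly one. It is unbounded by Lemma~\ref{lem:ends}. Hence $\mathcal G$ is a sequence
\[
 1<\alpha_2<\alpha_3<\cdots,\qquad \alpha_k\to\infty,\qquad
 \mathcal G_{k-1}=\{\alpha_k\}.
\]
The profile with parameter $\alpha_k$ is therefore the only nonconstant profile with intersection number $k$. The constant profile has intersection number one, and $w(0)$ is an increasing function of $\alpha$. The theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} J.~Bebernes and D.~Eberly, \emph{A description of self-similar blow-up for dimensions $n\ge3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988), 1--21.

\bibitem{BQ} C.~Budd and Y.-W.~Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations \textbf{82} (1989), 207--218.

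\bibitem{CW} W.~Chen and Z.~Wang, \emph{Uniqueness of prescribed-node radial bound states for a zero-mass double-power equation}, arXiv:2610.15405.

\bibitem{ChW} Z.~Cheng and S.~Wang, \emph{Uniqueness and radial nondegeneracy of nodal states for a mixed-power scalar field equation}, arXiv:2610.38347.

\bibitem{CRS} C.~Collot, P.~Rapha\"el and J.~Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019), no.~1255.

\bibitem{CGY} C.~Cort\'azar, M.~Garc\'ia-Huidobro and C.~S.~Yarur, \emph{On the uniqueness of sign changing bound state solutions of a semilinear equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 599--621.

\bibitem{ET} D.~Eberly and W.~C.~Troy, \emph{Existence of logarithmic-type solutions to the Kapila--Kassoy problem in dimensions 3 through 9}, J. Differential Equations \textbf{70} (1987), 309--324.

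\bibitem{FP} M.~Fila and A.~Pulkkinen, \emph{Backward selfsimilar solutions of supercritical parabolic equations}, Appl. Math. Lett. \textbf{22} (2009), 897--901.

\bibitem{GK} Y.~Giga and R.~V.~Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 297--319.

\bibitem{JL} D.~D.~Joseph and T.~S.~Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. \textbf{49} (1973), 241--269.

\bibitem{Kwong} M.~K.~Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{Lepin} L.~A.~Lepin, \emph{Countable spectrum of eigenfunctions of a nonlinear heat-conduction equation with distributed parameters}, Differential Equations \textbf{24} (1988), 799--805.

\bibitem{LSZ} T.~Liu, X.~Sun and W.~Zou, \emph{Uniqueness of bound states to the logarithmic Schr\"odinger equation}, arXiv:2606.19077.

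\bibitem{MM04} H.~Matano and F.~Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. \textbf{57} (2004), 1494--1541.

\bibitem{MM09} H.~Matano and F.~Merle, \emph{Classification of type I and type II behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. \textbf{256} (2009), 992--1064.

\bibitem{NS} Y.~Naito and T.~Senba, \emph{Existence of peaking solutions for semilinear heat equations with blow-up profile above the singular steady state}, Nonlinear Anal. \textbf{181} (2019), 265--293.

\bibitem{PQ} P.~Pol\'a\v cik and P.~Quittner, \emph{On the multiplicity of self-similar solutions of the semilinear heat equation}, Nonlinear Anal. \textbf{191} (2020), 111639.

\bibitem{Tang} M.~Tang, \emph{Uniqueness of bound states to $\Delta u-u+\abs u^{p-1}u=0$ in $\R^n$, $n\ge3$}, arXiv:2409.06915.

\bibitem{Troy} W.~C.~Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. \textbf{18} (1987), 332--336.

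\bibitem{Weidmann} J.~Weidmann, \emph{Spectral Theory of Ordinary Differential Operators}, Lecture Notes in Math. 1258, Springer, 1987.

\bibitem{ZZ} C.~Zhang and X.~Zhang, \emph{Uniqueness of bound states for sublinear elliptic equations}, arXiv:2606.17840.

\end{thebibliography}

\end{document}
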